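\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fv}{\mathfrak v}
\newcommand{\Fol}{\operatorname{Fol}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}\ }

\title[Jump inequalities on acylindrically hyperbolic groups]{Jump inequalities for ergodic averages on acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

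\begin{document}

\begin{abstract}
We prove the endpoint jump inequality, and the $r$-variational inequalities for $r>2$, for spherical and ball averages in every measure-preserving action of a finitely generated acylindrically hyperbolic group. The estimates hold on $L^p$ for all $p\in(1,\infty)$ and for every finite symmetric generating set. The radii run through a residue class modulo an integer $q$ determined by the Cayley graph, a restriction that is needed already for free groups. We also show that, in every isometric representation on a uniformly convex space, the averages of radii $n$ and $n+q$ differ by $O(1/n)$ in operator norm. The proof is operator-theoretic. It expresses the averages through renewal sequences of operators and derives a resolvent estimate for these sequences by counting.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes variational and jump inequalities for ergodic averages on a large class of nonamenable groups. Let $G$ be an infinite group with a finite symmetric generating set $S\not\ni1$. Write $|g|$ for the word length, and $S_n$ and $B_n$ for the sphere and the ball of radius $n$ about the identity. Suppose that $G$ acts on a $\sigma$-finite measure space $(X,\mu)$ by measure-preserving transformations. Put $\pi(g)f(x):=f(g^{-1}x)$ and
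\begin{equation}\label{eq:averages}
\sigma_n:=\frac1{|S_n|}\sum_{g\in S_n}\pi(g),\qquad
\beta_n:=\frac1{|B_n|}\sum_{g\in B_n}\pi(g).
\end{equation}
The fluctuations of a sequence $(a_n)_{n\in\N}$ are measured by its $r$-variation
\[
V^r(a_n:n\in\N):=\sup_{n_0<\dots<n_J}\Big(\sum_{j=1}^J|a_{n_j}-a_{n_{j-1}}|^r\Big)^{1/r}
\]
and by its jump count $N_\lambda(a_n:n\in\N)$. The latter is the supremum of all $J$ for which there are $m_1<n_1\le m_2<\dots\le m_J<n_J$ with $|a_{n_j}-a_{m_j}|>\lambda$ for every $j$.

For $G=\Z$, bounds for these quantities are due to Bourgain \cite{Bou} and to Jones, Kaufman, Rosenblatt and Wierdl \cite{JKRW}. Langowski, Mirek, Wright and Wr\'obel \cite{LMWW} recently showed that such bounds on $L^2$ can follow from operator structure alone: they hold for every decreasing sequence of positive semidefinite sub-Markov operators. These authors point to actions of general groups, where covering arguments break down, as a natural setting for operator methods. However, the averages \eqref{eq:averages} need not commute, and they are not ordered. They need not even converge: if each free generator of a free group sends $f$ to $-f$, then $\sigma_nf=(-1)^nf$. One is led to the following question.

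\begin{question}\label{q:main}
For which pairs $(G,S)$ is there $q\in\Z_+$ such that
\begin{align*}
\sup_{\lambda>0}\big\|\lambda N_\lambda(\sigma_{qn+j}f:n\in\N)^{1/2}\big\|_{L^p(X)}&\lesssim_p\|f\|_{L^p(X)},\\
\|V^r(\sigma_{qn+j}f:n\in\N)\|_{L^p(X)}&\lesssim_{p,r}\|f\|_{L^p(X)},\qquad r>2,
\end{align*}
for all measure-preserving actions, all $0\le j<q$ and all $p\in(1,\infty)$, and likewise for $\beta_n$?
\end{question}

Theorem \ref{thm:main} shows that such a $q$ exists whenever $G$ is acylindrically hyperbolic, for every $S$. This class contains all non-elementary hyperbolic and relatively hyperbolic groups, all but finitely many mapping class groups, and $\operatorname{Out}(F_n)$ for $n\ge2$; see \cite{Osi}. Some hypothesis on $G$ is necessary, since even the maximal inequality fails for suitable word metrics on lamplighter and Baumslag--Solitar groups \cite{Fuj}.

\subsection{Earlier work and outline of the method}
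The ergodic theory of the averages \eqref{eq:averages} is surveyed in \cite{Nev}. For free groups with free generators, Nevo and Stein \cite{NS} proved that $\sigma_{2n}f$ converges almost everywhere when $f\in L^p$ and $p>1$. Bufetov \cite{Buf} reached $L\log L$ by a martingale representation, and Tao \cite{Tao} showed that convergence fails on $L^1$. For hyperbolic groups, Ces\`aro means of the $\sigma_n$ were treated in \cite{FN,BKK}, and Bowen and Nevo \cite{BN} proved the maximal inequality. Bufetov, Klimenko and Series \cite{BKS} obtained convergence of $\sigma_{2n}f$ for Fuchsian groups with particular generators. Their proof uses a reversible coding, and no such coding is known for general hyperbolic groups. Jump inequalities are available for groups of polynomial growth \cite{HL}. For word-metric averages on nonamenable groups, we know of no earlier variational or jump estimate valid in all actions, apart from what the representation in \cite{Buf} gives for free groups.

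We use neither reversibility nor a finite automaton. The proof has three parts.
\begin{itemize}
\item[(i)] Theorem \ref{thm:renewal} proves jump inequalities for a renewal sequence of operators under a single resolvent estimate. It compares the sequence with the powers of a Markov operator, to which the square function theorem of Le Merdy and Xu \cite{LX1} applies.
\item[(ii)] Theorem \ref{thm:structure} decomposes the spheres of $G$ exactly into renewal sequences, with exponentially small end terms. The cut points are modelled on the cone points of Ornstein--Zernike theory \cite{CIV}, and the finiteness of the set of states adapts Cannon's cone type argument \cite{Can}.
\item[(iii)] The resolvent estimate comes from counting. Suppose that a vector $f$ is multiplied by approximately $z^{-|w|}$ by most elements $w$ of the renewal structure. Then $w_1w_2^{-1}$ multiplies $f$ by approximately $z^{|w_2|-|w_1|}$. Unless $z$ is very close to a root of unity of bounded order, varying $|w_2|-|w_1|$ produces more elements than a ball can hold.
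\end{itemize}
The estimate in (iii) is an analogue of the bounded angular ratio condition of \cite{BJR}, and of the time regularity of centered random walks \cite{Dun}. Here it is deduced from the symmetry $|g|=|g^{-1}|$ and the growth of balls, with no centering assumption.

\subsection{Notation}
We write $\N:=\{0,1,\ldots\}$ and $\Z_+:=\N\setminus\{0\}$. The letters $C$ and $\varepsilon$ denote positive constants that may change from line to line. Banach spaces are complex, and an operator on functions is \emph{positive} if it preserves nonnegativity. Fix $p\in(1,\infty)$ and $r>2$. For a sequence of functions $F=(F_n)_{n\in\N}$, the symbol $\cN(F)$ stands for either of
\[
\|V^r(F)\|_{L^p},\qquad \sup_{\lambda>0}\|\lambda N_\lambda(F)^{1/2}\|_{L^p}.
\]
Both are at most $\|V^2(F)\|_{L^p}$, and neither increases when $F$ is composed with a nondecreasing map of $\N$.

\section{Renewal sequences of operators}

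Let $\cW$ be a countable set. For $w\in\cW$, let $\theta_w>0$, let $\ell_w\in\Z_+$, and let $T_w$ be a linear isometry of a Banach space $\mathbb B$. Assume that
\[
\sum_w\theta_w=1,\qquad \sum_w\theta_we^{\varepsilon\ell_w}<\infty\quad\text{for some }\varepsilon>0.
\]
The \emph{renewal sequence} $(U_n)_{n\in\N}$ is defined by
\[
\Phi(z):=\sum_w\theta_wz^{\ell_w}T_w,\qquad
\cU(z):=(I-\Phi(z))^{-1}=\sum_{n\in\N}U_nz^n,\qquad |z|<1.
\]

\begin{theorem}\label{thm:renewal}
Assume that
\begin{equation}\label{eq:resolvent}
\|\cU(z)\|\lesssim|1-z|^{-1},\qquad |z|<1.
\end{equation}
Then $\|U_n-U_{n-1}\|\lesssim1/n$ for $n\in\Z_+$. If, in addition, $\mathbb B=L^p(X)$ and $T_wf=f\circ\tau_w$ for invertible measure-preserving maps $\tau_w$ of $X$, then
\[
\cN(U_nf:n\in\N)\lesssim\|f\|_{L^p(X)}.
\]
\end{theorem}

When every $\ell_w$ equals $1$, we have $U_n=\Phi(1)^n$ and \eqref{eq:resolvent} is Ritt's condition. The variational estimate in that case is due to Le Merdy and Xu \cite{LX2}. We use three known facts.

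\begin{enumerate}[itemsep=3pt]
\item[(F1)] We have $\cN(\sum_kF^{(k)})\lesssim\sum_k\cN(F^{(k)})$. Moreover, $\cN(AF)\lesssim a\,\cN(F)$ if $A$ is a positive operator, possibly between two measure spaces, of norm at most $a$ on every $L^s$ with $1\le s\le\infty$. For variations this is clear, since $V^r(AF)\le A(V^r(F))$. For jumps it follows in the same way from \cite[Section 2]{MSZ}, where the jump functional is shown to be comparable to the seminorm of the real interpolation space $[L^\infty(V^\infty),L^{\vartheta p}(V^{2\vartheta})]_{\vartheta,\infty}$. We take $\max\{1/p,1/2\}<\vartheta<1$.
\item[(F2)] If $\tau$ is an invertible measure-preserving map of a $\sigma$-finite space, then the averages $\frac1n\sum_{k<n}F\circ\tau^k$ satisfy $\cN\lesssim\|F\|_{L^p}$; see \cite{JKRW}.
\item[(F3)] If $P$ is a positive contraction on $L^p$ and $\sup_{|z|<1}|1-z|\,\|(I-zP)^{-1}\|<\infty$, then
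\[
\Big\|\Big(\sum_{k\in\Z_+}k|P^kF-P^{k-1}F|^2\Big)^{1/2}\Big\|_{L^p}\lesssim\|F\|_{L^p};
\]
see \cite[Theorem 3.3]{LX1}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:renewal}]
We proceed in four steps.

\step1 For small $\eta>0$, let $\Omega_\eta:=\{z:|z|<1+\eta|1-z|\}$. A bounded analytic function on $\Omega_\eta$ has Taylor coefficients $O(1/n)$ at the origin. To see this, apply Cauchy's formula on the contour $t\mapsto\varrho e^{it+\eta|t|/4}$, $|t|\le\pi$, and let $\varrho\nearrow1$.

The function $\Phi$ is analytic and Lipschitz near the closed unit disc. For each $z\in\Omega_\eta$ there is $z'$ with $|z'|<1$ and $|z-z'|<\eta|1-z|$. If $\eta$ is small, a Neumann series therefore shows that $I-\Phi(z)$ is invertible and that \eqref{eq:resolvent} holds throughout $\Omega_\eta$. Thus $(1-z)\cU(z)$ is bounded on $\Omega_\eta$, which gives the first assertion. From now on, $\mathbb B=L^p(X)$ and $T_wf=f\circ\tau_w$.

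\step2 We replace each holding time $\ell_w$ by a geometric variable with the same mean. Set
\[
\phi_\ell(z):=\frac{z}{1+(\ell-1)(1-z)},\qquad
\widetilde\Phi(z):=\sum_w\theta_w\phi_{\ell_w}(z)T_w.
\]
On $\Omega_\eta$ we have $\operatorname{Re}(1-z)>-\eta|1-z|$. Hence
\begin{equation}\label{eq:denominator}
|1+t(1-z)|\gtrsim1+t|1-z|,\qquad t\ge0,\ z\in\Omega_\eta.
\end{equation}
A direct computation gives
\[
\phi_\ell(z)-1+\ell(1-z)=\frac{\ell(\ell-1)(1-z)^2}{1+(\ell-1)(1-z)},
\]
while $|z^\ell-1+\ell(1-z)|\le\ell^2|1-z|^2\max\{1,|z|\}^\ell$. By the moment assumption,
\begin{equation}\label{eq:second-order}
\|\Phi(z)-\widetilde\Phi(z)\|\lesssim|1-z|^2,\qquad z\in\Omega_\eta.
\end{equation}

We claim that, after decreasing $\eta$, the inverse $\widetilde\cU(z):=(I-\widetilde\Phi(z))^{-1}=\sum_n\widetilde U_nz^n$ exists on $\Omega_\eta$ and satisfies $\|\widetilde\cU(z)\|\lesssim|1-z|^{-1}$. Near $z=1$ this follows from Step 1, \eqref{eq:second-order} and a Neumann series. If every $\ell_w$ equals $1$, then $\widetilde\Phi=\Phi$. Otherwise the continuous function $\sum_w\theta_w|\phi_{\ell_w}(z)|$ is less than $1$ for $|z|\le1$, $z\ne1$, which settles the points away from $1$.

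Consequently $\cU-\widetilde\cU=\cU(\Phi-\widetilde\Phi)\widetilde\cU$ is bounded on $\Omega_\eta$, and $\|U_n-\widetilde U_n\|\lesssim1/(n+1)$. With $s:=\min\{p,2\}>1$, we obtain
\[
\cN\big((U_n-\widetilde U_n)f:n\in\N\big)\lesssim\Big(\sum_n\|(U_n-\widetilde U_n)f\|_{L^p}^s\Big)^{1/s}\lesssim\|f\|_{L^p}.
\]
It remains to estimate $\cN(\widetilde U_nf:n\in\N)$.

\step3 Give $\mathbf X:=X\times\cW$ the product of $\mu$ and the finite measure $(\theta_w\ell_w)_w$. For a function $F=(F_w)_w$ on $\mathbf X$, define
\[
\mathsf EF:=\sum_w\theta_wF_w,\qquad
(PF)_w:=(1-\ell_w^{-1})F_w+\ell_w^{-1}T_w\mathsf EF.
\]
The operator $P$ is positive and preserves constants and integrals, so it is a contraction on $L^p(\mathbf X)$. The operator $\mathsf E$ is positive and bounded from $L^s(\mathbf X)$ to $L^s(X)$, uniformly in $1\le s\le\infty$.

Let $|z|<1$ and $\psi_\ell(z):=\ell/(1+(\ell-1)(1-z))$. The equation $(I-zP)F=H$ gives
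\begin{equation}\label{eq:solve}
F_w=\psi_{\ell_w}(z)H_w+\phi_{\ell_w}(z)T_w\mathsf EF,\qquad
\mathsf EF=\widetilde\cU(z)\sum_w\theta_w\psi_{\ell_w}(z)H_w.
\end{equation}
By \eqref{eq:denominator}, $|\psi_\ell(z)|\lesssim\min\{\ell,|1-z|^{-1}\}$. H\"older's inequality and Step 2 yield $\|\mathsf EF\|_{L^p}\lesssim|1-z|^{-1}\|H\|_{L^p}$, and then $\|F\|_{L^p}\lesssim|1-z|^{-1}\|H\|_{L^p}$. So $P$ satisfies the hypothesis of (F3).

Take $H_w:=\ell_w^{-1}T_wf$ in \eqref{eq:solve}. Then $z\mathsf EF=\widetilde\cU(z)\widetilde\Phi(z)f=\widetilde\cU(z)f-f$, that is,
\[
\widetilde U_0f=f,\qquad \widetilde U_{n+1}f=\mathsf EP^nH\quad(n\in\N).
\]
By (F1), it now suffices to prove that $\cN(P^nH:n\in\Z_+)\lesssim\|H\|_{L^p}$.

\step4 Let $M_n:=\frac1n\sum_{k<n}P^kH$. Consider the two-sided stationary chain $(w_k,e_k)_{k\in\Z}$ with the following transitions. With probability $1/\ell_{w_k}$ we have $e_k=1$, and $w_{k+1}$ is drawn from $\theta$. Otherwise $e_k=0$ and $w_{k+1}=w_k$. The skew product $\tau$ which shifts the chain and replaces $x$ by $\tau_{w_0}^{e_0}x$ is invertible and measure-preserving. Moreover, $P^kH$ is the conditional expectation of $H\circ\tau^k$ given $(x,w_0)$. Thus (F1) and (F2) give $\cN(M_n:n\in\Z_+)\lesssim\|H\|_{L^p}$.

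For $2^j\le n<2^{j+1}$, write $P^nH=M_{2^j}+\Delta_n$, and put
\[
Q_j:=\Big(\sum_{2^j\le k<2^{j+1}}k|P^kH-P^{k-1}H|^2\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, the total variation of $\Delta_n$ on the $j$-th dyadic block is at most $Q_j$. Summation by parts gives
\[
|\Delta_{2^j}|=2^{-j}\Big|\sum_{k=1}^{2^j}k(P^kH-P^{k-1}H)\Big|\lesssim\sum_{i\le j}2^{i-j}Q_i.
\]
Hence $V^2(\Delta_n:n\in\Z_+)\lesssim(\sum_jQ_j^2)^{1/2}$. The right-hand side is controlled by (F3), which completes the proof.
\end{proof}

\section{Counting in acylindrically hyperbolic groups}

From now on $G$ is acylindrically hyperbolic: it has a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Osi}. By a theorem of Balasubramanya \cite{Bal}, the space may be taken to be a Cayley graph $Y$ of $G$, for a possibly infinite generating set, which is quasi-isometric to a tree. Adding $S$ to this generating set is a bi-Lipschitz change of metric, so we may assume that it contains $S$. We work with two metrics,
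\[
d(g,h):=|g^{-1}h|,\qquad \rho(g,h):=\|g^{-1}h\|,
\]
where $\|g\|\le|g|$ is the length of $g$ in $Y$. A \emph{path} is an edge path in $Y$, and an \emph{$S$-path} uses only the generators in $S$. Set
\[
(g|h):=\tfrac12\big(\|g\|+\|h\|-\rho(g,h)\big),\qquad\text{so that}\qquad (g|gh)=\|g\|-(g^{-1}|h).
\]
For an integer $0\le l\le\|w\|$, let $w[l]$ be the vertex at distance $l$ from $1$ on a fixed $Y$-geodesic from $1$ to $w$. There is $\delta\in\Z_+$ for which the following statements hold.
\begin{enumerate}[itemsep=3pt]
\item[(Y1)] $(g|h)\ge\min\{(g|k),(k|h)\}-\delta$.
\item[(Y2)] Every path from $g$ to $h$ has a vertex $z$ with $\|z\|\le(g|h)+\delta$.
\item[(Y3)] If $(g|w)+\delta\le l\le(h|w)$, every path from $g$ to $h$ has a vertex $z$ with $\rho(z,w[l])\le\delta$.
\item[(Y4)] For each $K$ there are $\mathsf L(K),\mathsf N(K)\in\Z_+$ such that, if $\rho(y,y')\ge\mathsf L(K)$ and $a\in G$, then at most $\mathsf N(K)$ elements $g$ satisfy $\rho(g,y)\le K$ and $\rho(ga,y')\le K$.
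\end{enumerate}
Property (Y1) is hyperbolicity. For geodesic paths, (Y2) and (Y3) follow by approximating four points by a tree. They extend to all paths because, in a quasi-tree, a path passes uniformly close to each point of a geodesic with the same endpoints; see \cite[Section 2]{Bal}. Property (Y4) is acylindricity: if $g$ and $g'$ are two such elements, then $g'g^{-1}$ moves both $y$ and $y'$ by at most $2K$.

Fix $L:=\mathsf L(2\delta)+2\delta$, and let $\omega:=\lim_n|S_n|^{1/n}$. Since $G$ contains a nonabelian free subgroup, $\omega>1$.

\begin{theorem}\label{thm:counting}
There are $c,\alpha\in(0,1)$ for which the following hold.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=3pt]
\item $\omega^n\le|S_n|\le|B_n|\lesssim\omega^n$.
\item $|\{w\in B_n:(u|w)\ge K\}|\lesssim\omega^{n-K}$, uniformly in $u\in G$ and $K\ge0$.
\item $|\{g\in S_n:\|g\|\le2cn\}|\lesssim\omega^ne^{-\alpha n}$.
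\item Let $\cR_J$ be the set of endpoints of $S$-paths $1=p_0,\ldots,p_n$ with $cj\le\|p_j\|+J$ for all $j$. For all $J,K\in\N$ there is $R$ such that, if $u,w\in\cR_J$ and $(u|w)\le K$, then every $d$-geodesic from $u$ to $w$ meets $B_R$.
\item For each $\kappa>0$ there is $\kappa'>0$ such that, if $A\subseteq S_m$ and $A'\subseteq S_n$ satisfy $|A|\ge\kappa\omega^m$ and $|A'|\ge\kappa\omega^n$, then $|AA'|\ge\kappa'\omega^{m+n}$.
\end{enumerate}
\end{theorem}

Part (i) is due to Coornaert \cite{Coo} for hyperbolic groups, and to Yang \cite{Yang} when the word metric has a strongly contracting element. Step 1 below uses the extension trick of \cite{Yang} and an averaging device familiar from self-avoiding walks \cite{Hut}. Growth gaps of the kind in (iii) were established by Ding and Yang \cite{DY1}, and (iv) is related to the contraction properties in \cite{Choi,DY2}. We include proofs of the exact forms that we need.

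\begin{proof}[Proof of Theorem \ref{thm:counting}]
We prove the five parts in order.

\step1 We first show that
\begin{equation}\label{eq:shell}
\sum_{\|g\|=l}\omega^{-|g|}\lesssim1\qquad\text{uniformly in }l\in\N.
\end{equation}
The action has three independent loxodromic elements $t_1,t_2,t_3$; see \cite{Osi}. So there is $K$ with $(t_i^m|t_j^n)\le K-\delta$ for $i\ne j$ and all $m,n\in\Z$. Choose $n$ so that each $\|t_i^n\|$ exceeds both $2K+\delta$ and $\mathsf L(6K+4\delta)$. By (Y1), for any $g,w\in G$ there is $t\in\{t_1^n,t_2^n,t_3^n\}$ with $(g^{-1}|t)\le K$ and $(t^{-1}|w)\le K$, since each condition excludes at most one choice.

Let $\gamma:=gtw$. Since $(t|tw)\ge\|t\|-K>K+\delta$, property (Y1) gives $(g^{-1}|tw)\le K+\delta$. Symmetrically, $((gt)^{-1}|w)\le K+\delta$. Thus
\[
(g|\gamma)\ge\|g\|-K-\delta,\qquad (gt|\gamma)\ge\|gt\|-K-\delta,\qquad 0\le\|g\|+\|t\|-\|gt\|\le2K.
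\]
Suppose that $(g',w')$ gives the same $t$ and $\gamma$, and that $\|g'\|=\|g\|=l$. Then (Y1) yields $\rho(g,g')\le2K+4\delta$ and $\rho(gt,g't)\le6K+4\delta$. By (Y4), the map $(g,w)\mapsto\gamma$ has bounded multiplicity on $\{\|g\|=l\}\times G$. For $1/(2\omega)<x<1/\omega$ we conclude that
\[
\sum_{\|g\|=l}x^{|g|}\sum_{w\in G}x^{|w|}\lesssim\sum_{\gamma\in G}x^{|\gamma|}<\infty.
\]
Cancelling the common factor and letting $x\nearrow1/\omega$ proves \eqref{eq:shell}.

The numbers $u_n:=\omega^{-n}|S_n|$ are submultiplicative, so $u_n\ge1$. By \eqref{eq:shell}, $\sum_{k\le n}u_k\lesssim n+1$. Averaging the inequality $2\sqrt{u_n}\le u_k+u_{n-k}$ over $0\le k\le n$ gives (i).

\step2 We claim that for $u\in G$ and $K\in\N$ there is a set $D\subseteq\{h:\|h\|\le K+\delta\}$ with $\sum_{h\in D}\omega^{-|h|}\lesssim\omega^{-K}$ such that
\begin{equation}\label{eq:shadow}
(u|w)\ge K\quad\Longrightarrow\quad w=hw'\ \text{ with }\ h\in D\ \text{ and }\ |w|=|h|+|w'|.
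\end{equation}
If $K<L+\delta$ or $K>\|u\|$, take $D=\{1\}$ or $D=\emptyset$, respectively. Otherwise, by (Y3), a $d$-geodesic from $1$ to $w$ passes through a vertex $g$ with $\rho(g,u[K-L])\le\delta$. Since $(g|u)\le\|g\|\le K-\delta$, it later passes through a vertex $h=ga$ with $\rho(h,u[K])\le\delta$. Let $D$ be the set of all $h$ obtained in this way. We have $|h|=|g|+|a|$, $\|a\|\le L+2\delta$ and $|g|\ge K-L-\delta$. By (Y4), each $a$ allows at most $\mathsf N(2\delta)$ choices of $g$. The claim now follows by summing over $a$ with \eqref{eq:shell}. Together with (i), it implies (ii).

\step3 Fix $b>0$ with $e^{3b}<\omega$, and set $\varphi(g):=e^{-b\|g\|}$. By \eqref{eq:shell}, $\sum_v\omega^{-|v|}\varphi(v)<\infty$. If $K\le(g^{-1}|v)<K+1$, write $v=hv'$ as in \eqref{eq:shadow} with $u=g^{-1}$. Then $\|gv\|\ge\|g\|+\|v'\|-3K-\delta-2$. Summing over $v'$, $h$ and $K$, we find $C_1$ such that
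\[
\sum_{v\in G}\omega^{-|v|}\varphi(gv)\le C_1\varphi(g),\qquad g\in G.
\]
Iterate this $k+1$ times, starting from $g=1$. Each $g$ has at least $\binom{|g|}k$ factorizations $g=v_0\cdots v_k$ with $|g|=\sum_i|v_i|$, so
\[
\sum_{g\in G}\binom{|g|}k\omega^{-|g|}\varphi(g)\le C_1^{k+1}.
\]
Multiplying by $(2C_1)^{-k}$ and summing over $k$ shows that $\sum_ge^{2\alpha|g|}\omega^{-|g|}e^{-b\|g\|}<\infty$ for some $\alpha\in(0,1)$. This proves (iii) for any $c\in(0,1)$ with $2cb\le\alpha$.

\step4 We prove (iv). In this step the implied constants may depend on $J$ and $K$. By (Y2), the geodesic has a vertex $z$ with $\|z\|\le K+\delta$. Since $d(u,z)+d(z,w)\le|u|+|w|$, we may assume by symmetry that $d(z,w)\le|w|$. We show that $|z|=O(1)$.

Let $p_0,\ldots,p_n$ be a path witnessing $w\in\cR_J$, and let $z=z_0,z_1,\ldots$ be the geodesic from $z$ to $w$. We have $|z|\le2|w|\le2n\le2(\|w\|+J)/c$, so we may assume that $\|w\|\ge K+2\delta$. Put $y_i:=w[K+2\delta+iL]$ for $0\le i\le I$, with $I$ as large as possible. Repeated use of (Y3) gives times $t_0\le\dots\le t_I$ and $s_0\le\dots\le s_I$ with
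\[
\rho(p_{t_i},y_i)\le\delta,\qquad \rho(z_{s_i},y_i)\le\delta.
\]
The definition of $\cR_J$ gives $t_i\le Li/c+O(1)$ and $n\le LI/c+O(1)$.

Call $i<I$ a \emph{contact} if $(t_{i+1}-t_i)+(s_{i+1}-s_i)\le3L/c$. At a contact, put
\[
h:=p_{t_i}^{-1}z_{s_i},\qquad a:=p_{t_i}^{-1}p_{t_{i+1}},\qquad a':=z_{s_i}^{-1}z_{s_{i+1}}.
\]
Then $a$ and $a'$ lie in a fixed finite ball, and $\|a\|\ge\mathsf L(2\delta)$. Also $\rho(h,1)\le2\delta$ and $\rho(ha',a)\le2\delta$. By (Y4), $h$ lies in a fixed finite set, say in $B_{R_1}$.

If there is no contact, then $3LI/c\le t_I+s_I\le2n\le2LI/c+O(1)$. Hence $I$, $n$ and $|z|$ are bounded. Otherwise, let $i$ be the first contact. We have
\[
s_i+d(z_{s_i},w)=d(z,w)\le|w|\le t_i+R_1+d(z_{s_i},w),
\]
so $s_i\le t_i+R_1$. Therefore $3Li/c\le t_i+s_i\le2Li/c+O(1)$. Thus $i$ is bounded, and so is $|z|\le t_i+R_1+s_i$.

\step5 If $w\in S_n\setminus\cR_J$, a $d$-geodesic from $1$ to $w$ passes through some $g$ with $\|g\|<c|g|-J$, and in particular $|g|>J$. By (i) and (iii), $|S_n\setminus\cR_J|\lesssim e^{-\alpha J}\omega^n$. Using also (ii), choose $J$ and $K$, depending only on $\kappa$, so that at least $\kappa^2\omega^{m+n}/2$ pairs $(u,w)\in A\times A'$ satisfy $u^{-1},w\in\cR_J$ and $(u^{-1}|w)\le K$. For such a pair, (iv) places $u$ within $d$-distance $R$ of any fixed $d$-geodesic from $1$ to $uw$. Since $|u|=m$, each product arises from at most $(2R+1)|B_R|$ of these pairs. This proves (v).
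\end{proof}

\section{A renewal structure for the word metric}

Call $E\subseteq G$ \emph{sparse} if $\sum_{g\in E}(x/\omega)^{|g|}<\infty$ for some $x>1$. Call $\Lambda\subseteq G$ a \emph{renewal monoid} if it is freely generated, as a monoid, by a sparse set $\cW\not\ni1$ such that
\[
\sum_{w\in\cW}\omega^{-|w|}=1,\qquad
|w_1\cdots w_k|=|w_1|+\dots+|w_k|\quad(w_i\in\cW).
\]

\begin{theorem}\label{thm:structure}
There is a finite family $\mathfrak F$ of renewal monoids with the following property. For every $q\in\Z_+$ there are renewal monoids $\Lambda_1,\ldots,\Lambda_m$, each of the form $\{g\in\Lambda:|g|\in q\Z\}$ with $\Lambda\in\mathfrak F$, and sparse sets $E,A_i,A_i'$, such that multiplication defines a bijection
\[
\bigsqcup_{i=1}^mA_i\times\Lambda_i\times A_i'\longrightarrow G\setminus E
\]
and $|awa'|=|a|+|w|+|a'|$ for every triple in its domain.
\end{theorem}

The decomposition is exact, and this matters for the application. An error term of small but fixed density would be harmless for a maximal inequality, but it would not be controlled by our estimates for jumps.

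\begin{proof}[Proof of Theorem \ref{thm:structure}]
For a word $\gamma=s_1\cdots s_n$ in the alphabet $S$, write $g_j:=s_1\cdots s_j\in G$ and $\gamma[a,b]:=s_{a+1}\cdots s_b$. Order $S$, and let $\cL$ be the set of words such that, for every $j$, the letter $s_j$ is the least $s\in S$ with $|g_js^{-1}|<|g_j|$. Each element of $G$ is represented by exactly one word in $\cL$, and this word is geodesic. We identify $\cL$ with $G$. Subwords of words in $\cL$ belong to $\cL$, because a letter that shortens $g_a^{-1}g_j$ also shortens $g_j$.

\step1 Let $M\ge8\delta/c$ be a large integer, to be fixed in Step 2. Consider any word $\gamma$ of length $n$ and a multiple $i$ of $M$ in $[M,n-M]$. Put $h_j:=g_i^{-1}g_{i+j}$ for $-i\le j\le n-i$. We call $i$ a \emph{cut} of $\gamma$ if
\begin{equation}\label{eq:cut}
\|h_j\|\ge c(|j|+M)\quad\text{whenever }|j|\ge M,\qquad\text{and}\qquad (h_{-M}|h_M)\le cM/4.
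\end{equation}
Suppose that $i$ is a cut, and let $j'\le-M$ and $j\ge M$. Every vertex of the path $h_M,\ldots,h_j$ has $Y$-length at least $2cM$, so $(h_M|h_j)\ge2cM-\delta$ by (Y2). Similarly, $(h_{-M}|h_{j'})\ge2cM-\delta$. Two applications of (Y1) give $(h_{j'}|h_j)\le cM/4+2\delta$. Hence
\begin{equation}\label{eq:across}
(h_{j'}|h_j)\le cM/2,\qquad \rho(h_{j'},h_j)\ge c(j-j'+M).
\end{equation}
This has the following consequence, in which positions in a subword are numbered as in $\gamma$.
\begin{enumerate}
\item[(L)] The position $i$ is a cut of $\gamma$ if and only if it is a cut of both $\gamma[0,i+M]$ and $\gamma[i-M,n]$. In that case the cuts of $\gamma$ before $i$ are exactly those of the first subword, and the cuts after $i$ are exactly those of the second.
\end{enumerate}
The first assertion is immediate from \eqref{eq:cut}. For the second, let $i'\le i-M$ be a cut of $\gamma[0,i+M]$. The inequalities still needed to make $i'$ a cut of $\gamma$ are $\rho(g_{i'},g_b)\ge c(b-i'+M)$ for $b>i+M$, and these are supplied by \eqref{eq:across}. The argument on the right of $i$ is the same.

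\step2 We show that, for large $M$, the words $\gamma\in\cL$ with no cut in $[2M,|\gamma|-2M]$ form a sparse set.

Call a word in $\cL$ of length $\ell\ge M$ \emph{bad} if its $Y$-length is at most $2c\ell$, or if $\ell=2M$ and the last inequality in \eqref{eq:cut} fails at its midpoint. By Theorem \ref{thm:counting}(i)--(iii), there are $C_2\ge1$ and $\alpha'\in(0,1)$, independent of $M$, such that $|S_\ell|\le C_2\omega^\ell$ and at most $C_2\omega^\ell e^{-\alpha'\ell}$ words of length $\ell$ are bad.

Let $\gamma\in\cL$ have length $n\ge8M$ and no cut in $[2M,n-2M]$. Each multiple of $M$ in this range lies in a closed interval that carries a bad subword. Select disjoint intervals $I_1,\ldots,I_k$ from these greedily, in order of decreasing length. Each point of $[2M,n-2M]$ is then within distance $M+|I_j|\le2|I_j|$ of some $I_j$. Hence $\sum_j|I_j|\ge(n-4M)/5\ge n/10$, while $k\le n/M$.

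The intervals split $\gamma$ into $2k+1$ subwords. So the number of such words $\gamma$ is at most
\[
\omega^ne^{-\alpha'n/10}\sum_{k\le n/M}\binom{n+1}{2k}C_2^{2k+1}
\le C_2\,\omega^ne^{-\alpha'n/10}(C_2/t)^{2n/M}(1+t)^{n+1}
\]
for any $t\in(0,1)$. Take $t:=\alpha'/40$, and fix $M$ so large that $(C_2/t)^{2/M}\le e^t$. The bound is then $O(\omega^ne^{-\alpha'n/20})$, as required.

\step3 Call $u\in\cL$ \emph{marked} if $|u|-M$ is a cut of $u$. For a marked word $u$, let $\tail(u)$ be its last $2M$ letters, and put
\[
\Fol(u):=\{w:\ uw\in\cL\ \text{and}\ |u|-M\ \text{is a cut of}\ uw\}.
\]
The pair $(\tail(u),\Fol(u))$ is the \emph{state} of $u$. We claim that there are finitely many states.

Let $i:=|u|-M$ and $g:=g_i$. By (L), whether $i$ is a cut of $uw$ depends only on $\tail(u)$ and $w$. Suppose that it is, and let $v$ be $h_j$ or $h_js^{-1}$, where $j\ge M$ and $s\in S$. By \eqref{eq:cut}, both $g^{-1}=h_{-i}$ and $v$ belong to $\cR_{M+2}$. By \eqref{eq:across}, $(g^{-1}|v)\le M+1$. Theorem \ref{thm:counting}(iv) gives a fixed $R$ such that
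\[
|gv|-|g|=\min_{y\in B_R}\big(|gy|-|g|+d(y,v)\big).
\]
These numbers decide whether $uw\in\cL$. Thus $\Fol(u)$ is determined by $\tail(u)$ and the function $y\mapsto|gy|-|g|$ on $B_R$, which proves the claim.

Define a directed graph $\Gamma$ on the set of states as follows. Draw an edge, labelled by a nonempty word $w$, from the state of $u$ to the state of $uw$ whenever $w\in\Fol(u)$, the word $uw$ is marked, and $uw$ has no cut strictly between $|u|-M$ and $|uw|-M$. By (L), these conditions depend only on $w$ and the state of $u$. So does the state of $uw$, because (L) also gives
\[
\Fol(uw)=\{w':\ ww'\in\Fol(u)\ \text{and}\ M\ \text{is a cut of}\ \tail(uw)w'\}.
\]

Call a marked word \emph{initial} if it has only one cut. Call $v\in\Fol(u)$ \emph{terminal} at the state of $u$ if $uv$ has no cut after $|u|-M$. Split a word of $\cL$ with cuts $i_0<\dots<i_k$ at the positions $i_j+M$. By (L), this expresses it as $uw_1\cdots w_kv$, where $u$ is initial, $w_1,\ldots,w_k$ label a walk in $\Gamma$ from the state of $u$, and $v$ is terminal at the end of this walk. Conversely, (L) and induction show that every such sequence gives a word of $\cL$ with exactly these cuts. In particular, distinct walks from a given vertex are labelled by distinct words of $\cL$.

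By Step 2, the words without cuts and the initial words form sparse sets. The same is true of the edge labels and the terminal words, as one sees by prefixing the tail of the relevant state.

\step4 Fix $q$. Let $\Gamma_q$ be the graph whose vertices are pairs consisting of a state and a residue modulo $q$, and in which an edge $w$ of $\Gamma$ adds $|w|$ to the residue. An initial word $u$ is assigned the residue of $|u|$. Give an edge $w$ the weight $(x/\omega)^{|w|}$, and let $\mathbf M(x)$ be the finite matrix of total weights. Its entries are finite and continuous for $x$ near $1$. By Theorem \ref{thm:counting}(i), the total weight of the walks from any vertex is
\begin{equation}\label{eq:simple-pole}
O\big((1-x)^{-1}\big),\qquad x\nearrow1.
\end{equation}
Hence $\mathbf M(1)$ has spectral radius at most $1$. Call a strongly connected component \emph{critical} if its block of $\mathbf M(1)$ has spectral radius $1$. Equivalently, the loops at any of its vertices have infinite total weight at $x=1$.

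Choose one vertex in each critical component, and denote these by $\fv_1,\ldots,\fv_m$. By the Perron--Frobenius theorem, deleting them leaves a matrix of spectral radius less than $1$, and this persists for $x$ slightly greater than $1$. So the labels of walks whose interior vertices avoid $\fv_1,\ldots,\fv_m$ form a sparse set.

Let $\Lambda_i$ be the set of labels of loops at $\fv_i$. It is freely generated by the labels of first-return loops, which form a sparse set. Their total weight at $x=1$ is at least $1$ by criticality, and at most $1$ by \eqref{eq:simple-pole}. Thus $\Lambda_i$ is a renewal monoid, and its total weight is comparable to $(1-x)^{-1}$ as $x\nearrow1$.

No walk joins $\fv_i$ to $\fv_j$ for $i\ne j$. Otherwise, inserting loops at both ends would produce total weight $\gtrsim(1-x)^{-2}$, contrary to \eqref{eq:simple-pole}. Let $E$ consist of the words that have no cut or whose walk avoids every $\fv_i$. Each remaining word visits exactly one $\fv_i$, and we split it at its first and last visits. The possible first and last pieces form sparse sets $A_i$ and $A_i'$, and $E$ is sparse as well. By Step 3, the three pieces can be chosen independently, which gives the stated bijection.

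Finally, let $\mathfrak F$ consist of the loop monoids at all vertices of critical components of $\Gamma=\Gamma_1$. The loops at $\fv_i$ are precisely the loops at the underlying state whose length is divisible by $q$. They have infinite total weight, so that state lies in a critical component of $\Gamma$. This completes the proof.
\end{proof}

\section{Variational and jump inequalities for spheres and balls}

We now state the main result. Formula \eqref{eq:averages} defines $\sigma_n$ and $\beta_n$ for any linear representation $\pi$ of $G$.

\begin{theorem}\label{thm:main}
Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set $S$. There is $q\in\Z_+$, depending only on $G$ and $S$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},itemsep=3pt]
\item Let $p\in(1,\infty)$ and $r>2$. For every measure-preserving action of $G$ on a $\sigma$-finite space $X$, every $0\le j<q$ and every $f\in L^p(X)$,
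\begin{align}
\sup_{\lambda>0}\big\|\lambda N_\lambda(\sigma_{qn+j}f:n\in\N)^{1/2}\big\|_{L^p(X)}&\le C_p\|f\|_{L^p(X)},\label{eq:jump}\\
\|V^r(\sigma_{qn+j}f:n\in\N)\|_{L^p(X)}&\le C_{p,r}\|f\|_{L^p(X)}.\label{eq:variation}
\end{align}
The constants do not depend on the action.
\item For every representation of $G$ by linear isometries of a uniformly convex Banach space $\mathbb B$,
\begin{equation}\label{eq:regularity}
\|\sigma_{n+q}-\sigma_n\|_{\mathbb B\to\mathbb B}\le C_{\mathbb B}\,n^{-1},\qquad n\in\Z_+.
\end{equation}
\end{enumerate}
The same estimates hold with $\beta_n$ in place of $\sigma_n$.
\end{theorem}

We record some consequences and limitations before giving the proof.

\begin{enumerate}[label={\arabic*.},itemsep=5pt]
\item (\textit{Rates of fluctuation}). By \eqref{eq:jump}, the set on which $(\sigma_{qn+j}f)_n$ has at least $k$ jumps of size greater than $\lambda$ has measure $O\big((\lambda\sqrt k)^{-p}\|f\|_{L^p}^p\big)$, uniformly over all actions. No mixing, spectral gap or ergodicity is assumed. Inequality \eqref{eq:variation} contains the maximal inequality over all radii, as well as almost everywhere convergence along each residue class.
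\item (\textit{Other representations}). Part (ii) applies to all unitary representations. It also applies to trace-preserving actions on noncommutative $L^p$ spaces with $1<p<\infty$.
\item (\textit{Limitations}). The example in the introduction shows that one cannot always take $q=1$. The example of Tao \cite{Tao} rules out weak-type $(1,1)$ analogues of \eqref{eq:jump} and \eqref{eq:variation}. Our argument does not identify the least admissible $q$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\pi$ be an isometric representation on a uniformly convex space $\mathbb B$. This includes the representation on $L^p(X)$ in part (i).

\step1 Let $\Lambda$ be a renewal monoid with generating set $\cW$, and put
\[
\Phi_\Lambda(z):=\sum_{w\in\cW}\omega^{-|w|}z^{|w|}\pi(w).
\]
We claim that there is $q_\Lambda\in\Z_+$, independent of $\pi$ and $\mathbb B$, such that
\begin{equation}\label{eq:key}
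|1-z^{q_\Lambda}|\,\|f\|\lesssim\|(I-\Phi_\Lambda(z))f\|,\qquad |z|\le1,\ f\in\mathbb B.
\end{equation}

We first fix the constants. Let $Z_k$ be the product of $k$ independent elements of $\cW$, each with law $\omega^{-|w|}$. Then $\omega^{-n}|\Lambda\cap S_n|$ is the probability that $|Z_k|=n$ for some $k$. Let $\nu$ be the greatest common divisor of the lengths in $\cW$. By the classical renewal theorem, there are $\kappa>0$ and $n_0\in\nu\Z_+$ such that
\begin{equation}\label{eq:density}
|\Lambda\cap S_n|\ge2\kappa\omega^n,\qquad n\in\nu\Z,\ n\ge n_0.
\end{equation}
Take $\kappa'$ from Theorem \ref{thm:counting}(v), and choose $N\in\Z_+$ with $N\kappa'\omega^n>|B_n|$ for every $n$. Set
\[
q_\Lambda:=2\nu N!,\qquad \xi:=\frac1{4N!}.
\]

Suppose first that $|z|=1$. Let $\|f\|=1$, and let $\epsilon>0$ satisfy $\|(I-\Phi_\Lambda(z))f\|\le\epsilon$. Choose a functional $f^*$ with $\|f^*\|=f^*(f)=1$, and define
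\[
D(g):=1-\operatorname{Re}f^*\big(z^{|g|}\pi(g)f\big)\ge0.
\]
Since lengths add in $\Lambda$, the conditional expectation of $z^{|Z_{k+1}|}\pi(Z_{k+1})f$ given the first $k$ factors is $z^{|Z_k|}\pi(Z_k)\Phi_\Lambda(z)f$. Thus $D(Z_k)-k\epsilon$ is a supermartingale starting at $0$. Stop it at the first $k$ with $|Z_k|\ge n$, which is at most $n$. This gives
\[
\omega^{-n}\sum_{w\in\Lambda\cap S_n}D(w)\le n\epsilon.
\]
By uniform convexity, there is $\xi'>0$ such that $D(w)\ge\xi'$ whenever $\|z^{|w|}\pi(w)f-f\|>\xi$. In view of \eqref{eq:density}, the set
\[
K_n:=\{w\in\Lambda\cap S_n:\|z^n\pi(w)f-f\|\le\xi\}
\]
has at least $\kappa\omega^n$ elements for every multiple $n$ of $\nu$ with $n_0\le n\le\kappa\xi'/\epsilon$.

Let $h\in\Z_+$ be such that $n:=2n_0+N\nu h\le\kappa\xi'/\epsilon$, and put $n_i:=n_0+i\nu h$ for $1\le i\le N$. By Theorem \ref{thm:counting}(v), each of the $N$ sets
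\[
K_{n_i}K_{n-n_i}^{-1}\subseteq B_n
\]
has at least $\kappa'\omega^n$ elements. By the choice of $N$, two of them intersect. Every $g$ in the $i$-th set satisfies
\[
\|\pi(g)f-z^{n-2n_i}f\|\le2\xi.
\]
Hence $|z^{2k\nu h}-1|\le4\xi$ for some $1\le k<N$. Raising to the power $N!/k$ gives $|z^{q_\Lambda h}-1|\le1$.

If $\epsilon$ is small, the last inequality therefore holds for all $1\le h\le H$, with $H\gtrsim1/\epsilon$. Write $z^{q_\Lambda}=e^{it}$ with $|t|\le\pi$. Induction on $h$ shows that $|ht|\le\pi/3$ for all $h\le H$. So $|1-z^{q_\Lambda}|\lesssim\epsilon$. This bound is trivial when $\epsilon$ is not small, and \eqref{eq:key} follows for $|z|=1$.

Now let $|z|<1$, $\|f\|=1$ and $\epsilon:=\|(I-\Phi_\Lambda(z))f\|$. Since $\|\Phi_\Lambda(z)\|\le|z|$, we have $1-|z|\le\epsilon$. Both $\Phi_\Lambda$ and $z^{q_\Lambda}$ are Lipschitz on the closed disc, so \eqref{eq:key} follows from the estimate at a nearest point of the unit circle.

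\step2 Let $q$ be a common multiple of the numbers $q_\Lambda$ with $\Lambda\in\mathfrak F$, and apply Theorem \ref{thm:structure} with this $q$. Suppose that $\Lambda_i$ comes from $\Lambda\in\mathfrak F$. Define
\[
U_{i,k}:=\omega^{-qk}\sum_{w\in\Lambda_i\cap S_{qk}}\pi(w)\quad(k\in\N),\qquad U_{i,k}:=0\quad(k<0).
\]
This is the renewal sequence indexed by the generators $w$ of $\Lambda_i$, with $\theta_w=\omega^{-|w|}$, $\ell_w=|w|/q$ and $T_w=\pi(w)$. For $|z|<1$,
\[
\sum_{k\in\N}U_{i,k}z^{qk}=\frac1q\sum_{\zeta^q=1}\big(I-\Phi_\Lambda(\zeta z)\big)^{-1}.
\]
By \eqref{eq:key}, the right-hand side has norm $O(|1-z^q|^{-1})$. This is hypothesis \eqref{eq:resolvent} in the variable $z^q$. Theorem \ref{thm:renewal} gives
\begin{equation}\label{eq:U-regular}
\|U_{i,k+1}-U_{i,k}\|\lesssim(1+|k|)^{-1},\qquad k\in\Z.
\end{equation}
In the setting of part (i) it also gives
\begin{equation}\label{eq:U-jump}
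\cN(U_{i,n-k}f:n\in\N)\lesssim\|f\|_{L^p},\qquad\text{uniformly in }k\in\N,
\end{equation}
since the initial zeros contribute only $O(\|f\|_{L^p})$.

For the trivial one-dimensional representation we can say more. The function $1-\Phi(z)$ associated with $\Lambda_i$ is analytic near the closed unit disc. By \eqref{eq:resolvent}, its only zero in that disc is a simple zero at $z=1$. So in this case $U_{i,k}$ converges exponentially fast as $k\to\infty$.

\step3 Let $\Sigma_n:=\omega^{-n}\sum_{g\in S_n}\pi(g)$. Theorem \ref{thm:structure} gives the identity
\begin{equation}\label{eq:decomposition}
\Sigma_n=\mathbf E_n+\sum_{i=1}^m\ \sum_{\substack{a,b,k\in\N\\a+qk+b=n}}\mathbf A_{i,a}U_{i,k}\mathbf A'_{i,b},
\end{equation}
where $\mathbf A_{i,a}:=\omega^{-a}\sum_{g\in A_i\cap S_a}\pi(g)$, and $\mathbf A'_{i,b}$ and $\mathbf E_n$ are defined in the same way from $A_i'$ and $E$. These three operators are nonnegative combinations of the $\pi(g)$. By sparseness, their total masses are $O(e^{-\varepsilon a})$, $O(e^{-\varepsilon b})$ and $O(e^{-\varepsilon n})$, respectively.

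From \eqref{eq:U-regular} and \eqref{eq:decomposition} we get $\|\Sigma_{n+q}-\Sigma_n\|\lesssim1/n$. In the setting of part (i), fix $0\le j<q$. A triple $(i,a,b)$ with $a+b=qk+j$ contributes the sequence
\[
\big(\mathbf A_{i,a}U_{i,n-k}\mathbf A'_{i,b}f\big)_{n\in\N}
\]
to $(\Sigma_{qn+j}f)_{n\in\N}$. By (F1) and \eqref{eq:U-jump}, this sequence has $\cN\lesssim e^{-\varepsilon(a+b)}\|f\|_{L^p}$. Summing with (F1), and treating each $\mathbf E_n$ as a separate term, we obtain
\[
\cN(\Sigma_{qn+j}f:n\in\N)\lesssim\|f\|_{L^p}.
\]

It remains to normalize. Apply \eqref{eq:decomposition} to the trivial representation and use the end of Step 2. This gives $\omega^{-qn-j}|S_{qn+j}|=c_j+O(e^{-\varepsilon n})$ for some $c_j\ge1$. Hence
\[
\|\sigma_{qn+j}-c_j^{-1}\Sigma_{qn+j}\|\lesssim e^{-\varepsilon n}.
\]
This error is summable, so \eqref{eq:jump}, \eqref{eq:variation} and \eqref{eq:regularity} follow.

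For balls, we have $\omega^{-n}\sum_{g\in B_n}\pi(g)=\sum_{k=0}^n\omega^{-k}\Sigma_{n-k}$. This is again of the form \eqref{eq:decomposition}, with the factors $\omega^{-k}$ absorbed into $\mathbf E_n$ and $\mathbf A_{i,a}$. The same argument therefore applies to $\beta_n$.

Finally, the constants in part (i) are uniform in the action. Otherwise, the disjoint union of a sequence of actions with unbounded constants would be an action on a $\sigma$-finite space for which the inequality fails. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
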